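\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\A{{\cal A}}
\def\s{\sigma}
\def\qed{\hfill$\diamondsuit$\medskip}
\def\proof{\noindent{\it Proof.} }

\begin{document}

\title{On the isomorphism problem for systems\\ with non-positive ergodic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove an isomorphism theorem of Ornstein type in infinite measure. It concerns invertible systems which induce a Gibbs measure on a full shift, with a return time whose tail is $c\,n^{-\alpha}(1+O(n^{-\epsilon}))$, $0<\alpha\le 1$. Two such systems are isomorphic, up to a rescaling of the measure, if and only if they have the same exponent $\alpha$ and the same ratio $h/c$, where $h$ is the Krengel entropy. The same two numbers decide when one is a factor of the other. The theorem becomes false if the error $O(n^{-\epsilon})$ is replaced by $o(1)$.

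\noindent
Two further results need no regularity of the tail. Every system of this kind whose return time has finite entropy is isomorphic to a Markov shift. Two null recurrent aperiodic Markov shifts of finite entropy are isomorphic whenever the quotient of their renewal generating functions is a unit of the Wiener algebra and their normalized entropies agree.

\noindent
As an application we classify the natural extensions of a standard class of interval maps with an indifferent fixed point and an infinite invariant measure.
\end{abstract}

\section{Introduction}
By the theorems of Ornstein and of Friedman and Ornstein, the natural extension of a probability preserving system with a weak Bernoulli generator is determined up to isomorphism by its entropy \cite{Or}, \cite{FO}. In \cite{Is} Isola studied symbolic models of intermittent maps and arranged them according to their {\sl ergodic degree} $d$, where $d+1$ is the order of the first infinite moment of the return time. For $d>0$ the invariant measure is finite, and the weak Bernoulli property obtained there settles the isomorphism problem. For $-1<d\le0$ the measure is infinite. In that range the system is compared with a renewal chain, its {\sl Markov approximation}, through the asymptotics of return probabilities. Such asymptotics have since been much developed (see \cite{MT}, \cite{Go}), but they do not say when two of these systems are the same.

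\noindent
Invariants have long been available: the entropy of Krengel \cite{Kr}, the asymptotic type of Aaronson \cite{Aa1}, \cite{Aa2}, and the normalized wandering rates computed by Thaler for interval maps \cite{Th2}. The closest results known to us in the converse direction are those of Aaronson and Keane \cite{AK} and of Aaronson, Liggett and Picco \cite{ALP}, who proved isomorphism theorems for recurrent random walks under moment conditions. Those systems are Markov and have infinite entropy, and the method rests on an exact factorization of their renewal sequences. Intermittent maps are in general not Markov chains, and their entropy is finite. We know of no earlier isomorphism theorem for them.

\noindent
Here we show that the known invariants are complete. Suppose that the return time has tail $c\,n^{-\alpha}(1+O(n^{-\epsilon}))$ with $0<\alpha\le1$, so that $d=\alpha-1$, and let $h$ be the entropy. Then
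$$
\hbox{\sl the pair $(\alpha,\,h/c)$ is a complete isomorphism invariant}
$$
(Theorem \ref{main}). Some control of the error term is necessary, even for Markov chains (Theorem \ref{counter}).

\noindent
The plan is the following. Section \ref{towers} fixes the class of systems. In Section \ref{bern} we recall Thouvenot's relative theory, whose use in this problem goes back to \cite{AK}, and prove a lemma on hidden regeneration times. In Section \ref{regen} we reduce each system to a renewal shift, up to multiplication by a Bernoulli shift. In Section \ref{gen} two renewal shifts are compared by stopping their renewal processes, after a finite expected number of steps, at positions with the same law. The auxiliary Bernoulli shift is removed in Section \ref{entropy}. The classification is proved in Section \ref{class}, and the counterexample is built in Section \ref{error}. The Appendix treats interval maps.

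\section{Towers over shift spaces}\label{towers}
By a {\sl system} $X=(X,m,T)$ we mean an invertible, conservative, ergodic, measure preserving transformation of a standard $\s$-finite measure space. Factor maps and isomorphisms ($\cong$) preserve the measure exactly, and $\lambda X$ is $X$ with its measure multiplied by $\lambda>0$. An equivalent invariant measure is unique up to a constant, so $X$ and $X'$ are conjugate as nonsingular transformations precisely when $X\cong\lambda X'$ for some $\lambda$.

\noindent
For $0<m(E)<\infty$ let $X_E$ be the first return map to $E$, with the normalized measure. The {\sl entropy}
$$
h(X):=m(E)\,h(X_E)
$$
does not depend on $E$ \cite{Kr}. It does not increase under factor maps, and $h(\lambda X)=\lambda h(X)$.

\noindent
Let $\A$ be a countable alphabet, $\rho$ an ergodic shift invariant probability on $\A^\Z$ charging every letter, and $\tau:\A\to\N=\{1,2,\dots\}$ a {\sl height} function. Put
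$$
p_n=\rho(\tau(\s_0)=n),\qquad d_n=\sum_{k>n}p_k,\qquad H(p)=-\sum_n p_n\log p_n .
$$

\noindent
{\bf PROPERTIES.} {\sl We always assume the following.}
\begin{enumerate}
\item {\sl One has $\rho(\s_0=b\,|\,\s_1,\s_2,\dots)=\psi(b\s_1\s_2\dots)$, where $\psi>0$ and, for some $C_0>0$ and $0<\theta<1$,
$$
|\log\psi(\s)-\log\psi(\s')|\le C_0\,\theta^n
$$
whenever $\s$ and $\s'$ have their first $n\ge1$ letters in common.}
\item {\sl The law $p$ is aperiodic, that is $\gcd\{n:p_n>0\}=1$, and has infinite mean.}
\end{enumerate}

\begin{definition}
The {\rm Gibbs tower} of $(\rho,\tau)$ is the space $X=\{(\s,l):0\le l<\tau(\s_0)\}$, with the product of $\rho$ and counting measure. The map raises $l$ by one, and sends the top of the column over $\s$ to the bottom of the column over the shifted sequence. The {\rm height factor} $Y(X)$ is the tower over the process $(\tau(\s_i))_{i\in\Z}$.
\end{definition}
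The base has measure one, so $h(X)$ is the entropy of $\rho$. It is positive because $0<\psi<1$ almost everywhere. The tail condition used in the classification is
\begin{equation}\label{R}
d_n=c\,n^{-\alpha}\,(1+O(n^{-\epsilon})),\qquad 0<\alpha\le1,\quad c>0,\quad\epsilon>0.
\end{equation}
It is assumed only where stated. It implies $H(p)<\infty$, since $H(p)\le 1+2\sum p_n\log n$.

\medskip\noindent
{\bf Example 1.} The two-sided Markov shift of an irreducible, aperiodic, null recurrent chain is a Gibbs tower once a reference state is given mass one. The letters are the excursions from that state, and they are independent. Conversely, a tower over independent letters is a Markov shift on the states $(b,l)$. If the letters are the heights themselves, independent with law $p$, we obtain the {\sl renewal shift} $R_p$. Its renewal sequence $(a_n)$ is given by
$$
A(z)=\sum_{n\ge0}a_nz^n=\frac1{1-p(z)},\qquad p(z)=\sum_{n\ge1}p_nz^n .
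$$

\noindent
{\bf Example 2.} The natural extensions of the systems of \cite{Is} with $d\le0$ are Gibbs towers. The letters are the times between visits to the state $1$, and $\log\psi$ is the normalized induced potential. The Markov approximation of \cite{Is} is $R_p$.

\medskip\noindent
We may attach to the letters of a Gibbs tower independent {\sl marks} from a countable set. The result is a Gibbs tower with the same $p$, which has the original one as a factor. In this way the entropy can be raised by any amount in $[0,\infty]$.

\section{Bernoulli extensions}\label{bern}
Let $B$ be the shift on $[0,1]^\Z$ with the product Lebesgue measure.

\begin{definition}
A factor map $X\to Y$ is {\rm Bernoulli} if there is a factor map $Y\times B\to X$ whose composition with it is the projection onto $Y$. We write $X\approx X'$ if $X\times B\cong X'\times B$.
\end{definition}
Since $B\times B\cong B$, a composition of Bernoulli maps is Bernoulli. If a composition $W\to X\to Y$ is Bernoulli, so is $X\to Y$.

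\noindent
Let $E\subset Y$ have finite positive measure. The system induced by $Y\times B$ over $E$ is isomorphic, over $Y_E$, to $Y_E\times B$: merge the uniform variables read during one excursion from $E$ into a single one. Hence $Y\times B$ is a system. Moreover an extension $X$ of $Y$ is the tower over $X_E$ with a $Y_E$-measurable height. Therefore $X\to Y$ is Bernoulli if and only if $X_E\to Y_E$ is.

\noindent
We quote two results on probability preserving systems. Entropies may be infinite in both.
\begin{itemize}
\item (Ornstein \cite{Or}.) {\sl Bernoulli shifts of equal entropy are isomorphic.}
\item (Thouvenot \cite{Tho}; see also \cite{Ki}, \cite{Au}.) {\sl If $Y$ is ergodic, every factor of $Y\times B$ which contains $Y$ is isomorphic, over $Y$, to $Y\times B'$ for some Bernoulli shift $B'$, possibly trivial.}
\end{itemize}

\begin{lemma}\label{rel}
Let $Y$ be a system.
\begin{enumerate}
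\item If $X\to Y$ is Bernoulli then $X\approx Y$.
\item If $h(Y)<\infty$ then, for each $h\in[h(Y),\infty]$, there is a Bernoulli extension of $Y$ with entropy $h$, and it is unique up to isomorphism.
\end{enumerate}
\end{lemma}
\proof
By Thouvenot's theorem, the Bernoulli extensions of $Y$ are exactly the towers over the products $Y_E\times B'$, with the return time to $E$ as height. Such a tower has entropy $h(Y)+m(E)h(B')$, so the second statement follows from Ornstein's theorem. Multiplying the tower by $B$ replaces $B'$ with $B'\times B\cong B$, which gives the first.
\qed

\noindent
Let $v$ be a probability on the non-empty finite words over a countable alphabet, with finite mean length $1/\beta$. The {\sl stationary concatenation} of independent words of law $v$ is an ergodic process $(x,C)$. Here $x=(x_i)_{i\in\Z}$ is the sequence of letters and $C\subset\Z$ is the set of sites where a word begins. We call the words {\sl blocks} and the points of $C$ {\sl cuts}. One has $\Prob(0\in C)=\beta$.

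\noindent
Suppose that the letters have heights. Let $W$ be the tower over $(x,C)$ and let $q$ be the law of the total height of a block. Inducing on the cuts shows that $W$ is $\beta$ times the tower over the independent blocks. A block can be generated from its height and one uniform variable. Hence
\begin{equation}\label{blocks}
W\to\beta R_q\quad\hbox{is Bernoulli.}
\end{equation}
The next lemma deals with the opposite projection, which forgets the cuts.

\begin{lemma}\label{cuts}
Let $y_i=f(x_i)$, where $f$ is a map on the alphabet. Assume that every value taken by $y_0$ with positive probability is the image of a one-letter block of positive $v$-probability. Then the factor map $(x,C)\mapsto y$ is Bernoulli.
\end{lemma}
\proof
Let $P$ be the law of $y_{\ge0}=(y_0,y_1,\dots)$ and let $Q\ll P$ be its law given $0\in C$. Let $w(b)>0$ be the probability that a block consists of one letter with image $b$. For a word ${\bf b}=b_0\dots b_{k-1}$ we have
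$$
Q\ge w(b_0)\cdots w(b_{k-1})\;\delta_{\bf b}\otimes Q ,
$$
so that $\delta_{\bf b}\otimes Q\ll Q$. Decomposing at the first cut $\ge0$ shows that $P$ is a mixture of such measures, whence $P\ll Q$. Decomposing at the first cut $>0$ shows that $Q$ is a mixture of measures $\delta_{b}\otimes(\delta_{\bf b}\otimes Q)$, whence $Q\ll w\otimes Q$.

\noindent
Let $K(y_{\ge0},\cdot)$ be the law of the block starting at $0$, given $0\in C$ and $y_{\ge0}$. By the above it is defined $P$-almost everywhere, and the mass it gives to one-letter blocks is
$$
k(y_{\ge0})=\frac{d(w\otimes Q)}{dQ}(y_{\ge0})>0\qquad P\hbox{-a.e.}
$$
At each site $i$ divide $[0,1]$ into intervals indexed by the words, in a fixed order, with lengths $K(y_{\ge i},\cdot)$. Using additional independent randomness, choose $\xi_i$ as follows. If $i\notin C$ it is uniform in $[0,1]$. If $i\in C$ it is uniform in the interval of the block which starts at $i$.

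\noindent
Let ${\cal H}_i$ be generated by the whole of $y$, by $\xi_{<i}$, and by the blocks which start before $i$ together with their positions. Then $C\cap(-\infty,i]$ is ${\cal H}_i$-measurable. Given a cut at $i$, the later blocks are independent of the earlier ones. So on $\{i\in C\}$ the block starting at $i$ has law $K(y_{\ge i},\cdot)$ given ${\cal H}_i$. Thus $\xi_i$ is always uniform given ${\cal H}_i$. It follows that $\xi_{\ge i}$ is an independent uniform sequence, independent of ${\cal H}_i$. In particular $(y,\xi)$ is the product of the process $y$ and $B$.

\noindent
The block starting at a cut $i$ is determined by $y$ and $\xi_i$. It therefore remains to prove that $C$ is a function of $(y,\xi)$. Let $\tilde C$ be a conditionally independent copy of $C$ given $(y,\xi)$. The joint process is stationary. The conditional law of $C\cap(-\infty,0]$ given $(y,\xi)$ depends only on $(y,\xi_{<0})$, and the same is true for $\tilde C$. Hence $\xi_{\ge0}$ is independent of
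$$
{\cal G}=\s\bigl(y,\ \xi_{<0},\ C\cap(-\infty,0],\ \tilde C\cap(-\infty,0]\bigr).
$$
Suppose that the event $0\in C\setminus\tilde C$ has positive probability. On this event the first positive point $j$ of $\tilde C$ is ${\cal G}$-measurable. With conditional probability $\prod_{0\le i<j}k(y_{\ge i})>0$, all of $\xi_0,\dots,\xi_{j-1}$ select one-letter blocks. Then $j\in C$, and $C$ agrees with $\tilde C$ from $j$ on. So $C\triangle\tilde C$ has a largest element with positive probability, which is impossible for a stationary random set. By symmetry and stationarity, $C=\tilde C$ almost surely.
\qed

\section{A regeneration scheme}\label{regen}
Regenerative representations of Gibbs measures are due to Lalley \cite{La} and Berbee \cite{Be}. The construction below is close to that of \cite{CFF}. We give the details because we need to know which of its projections are Bernoulli.

\begin{proposition}\label{reg}
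Let $X$ be a Gibbs tower.
\begin{enumerate}
\item The map $X\to Y(X)$ is Bernoulli.
\item There are $\beta>0$ and an aperiodic law $q$ of infinite mean such that $X\approx\beta R_q$. If $H(p)<\infty$ then $H(q)<\infty$.
\item If $d_n$ satisfies {\rm(\ref{R})}, then so does $\beta\sum_{k>n}q_k$, with the same $\alpha$ and $c$.
\end{enumerate}
\end{proposition}
\proof
Let $\psi_k(b_0\dots b_k)$ be the infimum of $\psi$ on the cylinder $[b_0\dots b_k]$, and put $\psi_{-1}=0$. Then $\psi_k\uparrow\psi$ and $\psi_k/\psi\ge\exp(-C_0\theta^{k+1})$. Given $\s$, choose independent integers $r_i\ge0$ with
$$
\Prob(r_i\le k\,|\,\s)=\frac{\psi_k(\s_i\dots\s_{i+k})}{\psi(\s_i\s_{i+1}\dots)},
$$
and put $x_i=(\s_i,r_i)$. The tower $W$ over the process $x$, with height $\tau(\s_0)$, is by construction a Bernoulli extension of $X$. Moreover
\begin{equation}\label{pair}
\Prob\bigl(x_i=(b,k)\,|\,x_{>i}\bigr)=(\psi_k-\psi_{k-1})(b\,\s_{i+1}\dots\s_{i+k}).
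\end{equation}

\noindent
Call a word ${\bf w}=((b_l,k_l))_{0\le l<n}$ {\sl closed} if $l+k_l<n$ for all $l$. By (\ref{pair}), the probability that a closed word occupies a given interval, given everything to the right of the interval, is a number $v({\bf w})$ depending on the word only. This number is multiplicative under concatenation.

\noindent
Declare $i$ a cut if $l+r_l<i$ for all $l<i$. This means that the word on $[i-n,i)$ is closed for every $n$. So the conditional probability of a cut at $i$, given $x_{\ge i}$, is a constant $\beta$. Conditioning on $\s$ instead, we find
$$
\beta\ge\beta_0:=\exp\bigl(-C_0\theta/(1-\theta)\bigr)>0 .
$$
The process $x$ is ergodic, so there are infinitely many cuts in both directions. If $0$ is a cut, then $n>0$ is a cut exactly when the word on $[0,n)$ is closed. The blocks between cuts are therefore the closed words with no proper closed prefix. The probability of a cut at $0$ followed by the blocks ${\bf w}_1,\dots,{\bf w}_j$ is $\beta\,v({\bf w}_1)\cdots v({\bf w}_j)$. Thus $x$, with its cuts, is a stationary concatenation.

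\noindent
Each $(b,0)$ is a one-letter block, of probability $\psi_0(b)>0$. Lemma \ref{cuts} with $f(b,k)=\tau(b)$ shows that $W\to Y(X)$ is Bernoulli, and the first statement follows.

\noindent
By (\ref{blocks}) and Lemma \ref{rel} we have $X\approx W\approx\beta R_q$. The law $q$ is aperiodic because its support contains that of $p$, and its mean is infinite because $W$ has infinite measure. The height of a block is determined by its length and by the list of the heights of its letters. The length has finite mean, hence finite entropy. Given the length, the entropy of the list is at most the expectation of $-\sum\log p_{\tau(\s_i)}$ over the block, which is $H(p)/\beta$ by Kac's formula. This proves the second statement.

\noindent
For the third, divide an interval of $k^2$ sites into $k$ intervals of length $k$. Given $\s$, these carry closed words independently, each with probability at least $\beta_0$. For each of them, the probability that some site $l$ to its left has $l+r_l$ beyond its right end is $O(\theta^k)$. So $k^2$ consecutive sites contain no cut with probability at most $(1-\beta_0)^k+O(k\theta^k)$. Also, by Property 1,
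$$
\rho\bigl(\tau(\s_i)>n,\ \tau(\s_j)>n\bigr)\le e^{C_0}d_n^2\qquad(i\ne j).
$$
Let $\delta=\alpha/10$. Call a block {\sl bad} if it has more than $n^\delta$ letters, or two letters of height greater than $n^{1-2\delta}$. By the last two estimates, the probability that $0$ lies in a bad block is
$$
O\bigl(n^{2\delta-2\alpha(1-2\delta)}\bigr)=O(n^{-7\alpha/5}).
$$
The height of any other block exceeds that of its tallest letter by at most $n^{1-\delta}$. Now $\beta\sum_{k>n}q_k$ is the number per site of blocks of height greater than $n$, and $d_n$ is the number per site of letters of height greater than $n$. Hence
$$
d_n-O(n^{-7\alpha/5})\le\beta\sum_{k>n}q_k\le d_{\lfloor n-n^{1-\delta}\rfloor}+O(n^{-7\alpha/5}),
$$
which gives (\ref{R}) with a possibly smaller $\epsilon$.
\qed

\section{Renewal shifts and generating functions}\label{gen}
We identify sequences with power series. Let $\ell^1$ be the Wiener algebra of power series with absolutely summable coefficients, with norm $\Vert\cdot\Vert$. By Wiener's lemma, its units are the elements without zeros in the closed unit disk.

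\begin{proposition}\label{wiener}
Let $p$ and $p'$ be aperiodic laws of infinite mean. Suppose that
\begin{equation}\label{W}
\gamma(z):=\frac{1-p(z)}{1-p'(z)}=\frac{A'(z)}{A(z)}\quad\hbox{belongs to }\ell^1,\qquad\gamma(1)\ne0 .
\end{equation}
Then $R_p\approx\gamma(1)R_{p'}$.
\end{proposition}
Primes refer to the second system and are not derivatives. Note that $\gamma(1)>0$, since $\gamma$ is positive on $[0,1)$.

\medskip
\proof
Consider a walk from $0$ with independent steps of law $p$, and a randomized stopping time $N\ge1$ of finite mean. Let $q$ be the law of the stopped position, and let $\eta_n$ be the probability that the walk visits $n$ and takes a further step. Balancing arrivals and departures at each site gives
\begin{equation}\label{balance}
1-q=\eta\,(1-p),\qquad\eta(1)=\E N .
\end{equation}
For each stopping rule used below we shall check that
\begin{equation}\label{stop}
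R_q\approx\eta(1)\,R_p .
\end{equation}

\noindent
{\sl Step 1: a reduction.} Fix $M\ge1$ and $0<t<1$, and stop with probability $t$ at each visit to $[M,\infty)$. To verify (\ref{stop}), toss a $t$-coin at each renewal epoch of $R_p$. Call the epoch a cut if the toss succeeds and the previous cut lies at distance at least $M$. A success which follows a gap of length at least $M$ is a cut in any case, and there are such successes arbitrarily far in the past. So the rule determines the cuts from the past gaps and tosses. The resulting system is a Bernoulli extension of $R_p$, and its blocks are independent copies of the stopped walk. Now (\ref{stop}) follows from (\ref{blocks}) and Lemma \ref{rel}.

\noindent
The support of $q$ is $\{n\ge M:a_n>0\}$, so $q$ is aperiodic. By (\ref{balance}), $\eta$ has no zeros in the closed disk and is a unit. If we apply rules of this kind to $p$ and $p'$, the pair $(q,q')$ satisfies (\ref{W}) with $\gamma\eta/\eta'$ in place of $\gamma$. By (\ref{stop}) it is enough to prove the proposition for the new pair.

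\noindent
Take first $t=1/2$, and $M$ so large that $a_n,a_n'>0$ for $n\ge M$. We may thus assume that {\sl both $p$ and $p'$ have support $[M,\infty)$.}

\medskip\noindent
{\sl Step 2: making $\gamma$ close to $1$.} Now stop after every step with probability $t$ for the first walk, and with probability $t'=t/\gamma(1)$ for the second. This is again a rule of Step 1, and it does not change the supports. The new renewal generating functions are $A_t=1-t+tA$ and $A'_{t'}=1-t'+t'\gamma A$. Their quotient $\gamma_t$ satisfies
$$
\gamma_t-1=\frac{t-t'}{A_t}+\Bigl(\frac{\gamma}{\gamma(1)}-1\Bigr)G_t,\qquad G_t:=\frac{tA}{A_t}=\sum_{k\ge0}t(1-t)^kp^k .
$$
Here $\Vert1/A_t\Vert=2$ and $\Vert G_t\Vert=1$. The law $p$ charges $M$ and $M+1$, so it is a mixture of $z^M(1+z)/2$ and another probability. Since $\Vert(1-z)\,2^{-j}(1+z)^j\Vert\to0$, we get $\Vert(1-z)p^k\Vert\to0$ as $k\to\infty$. Hence $\Vert(1-z)G_t\Vert\to0$ as $t\to0$. The polynomial multiples of $1-z$ are dense among the elements of $\ell^1$ which vanish at $1$. Therefore $\Vert\gamma_t-1\Vert\to0$, and we may assume in addition that
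$$
\Vert\gamma-1\Vert\le1/2 .
$$

\noindent
{\sl Step 3: a common stopped law.} We use a variant, for two different walks, of the filling scheme of \cite{Ro}. Put $\eta_0=\eta_0'=1$ and $q_0=0$. For $n\ge1$ define recursively
$$
g_n=\sum_{k<n}\eta_k\,p_{n-k},\qquad g'_n=\sum_{k<n}\eta'_k\,p'_{n-k},
$$
$$
q_n=\min(g_n,g_n'),\qquad\eta_n=g_n-q_n,\qquad\eta_n'=g_n'-q_n .
$$
As formal power series, $\eta(1-p)=1-q=\eta'(1-p')$, and so $\eta'=\gamma\eta$. For each $n\ge1$ one of the non-negative numbers $\eta_n$, $\eta_n'$ is zero. Hence, for every $L$,
$$
\sum_{n=1}^L(\eta_n+\eta_n')=\sum_{n=0}^L\bigl|\bigl((\gamma-1)\eta\bigr)_n\bigr|\le\frac12\Bigl(1+\sum_{n=1}^L\eta_n\Bigr).
$$
It follows that $\eta(1)$ and $\eta'(1)=\gamma(1)\eta(1)$ are finite.

\noindent
Stop the first walk, on arrival at $n$, with probability $q_n/g_n$. By induction it arrives at $n$ with probability $g_n$ and leaves $n$ with probability $\eta_n$. So $\E N=\eta(1)<\infty$, and the stopped position has law $q$.

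\noindent
Form the stationary concatenation of independent copies of the list of steps up to $N$. Read from a cut, the letters are independent with law $p$, because $N$ is a stopping time. By the ergodic theorem, the stationary letter process is then independent with law $p$ as well. For $n\ge M$ we have $q_n\ge\min(p_n,p_n')>0$, so every letter occurs as a one-letter block. By Lemma \ref{cuts} the tower over the concatenation is a Bernoulli extension of $R_p$. Together with (\ref{blocks}) this gives (\ref{stop}).

\noindent
The same holds for the second walk, with the same $q$. Therefore $\eta(1)R_p\approx R_q\approx\gamma(1)\eta(1)R_{p'}$.
\qed

\begin{remark}{\rm
Condition (\ref{W}) holds if, for large $n$, one has $a_n'=b_na_n$ with $(b_n)$ of bounded variation and with limit $b_\infty>0$. Indeed, up to a polynomial,
$$
A'=b_\infty A+\sum_k(b_k-b_{k+1})\sum_{n\le k}a_nz^n .
$$
By (\ref{balance}), applied to the first passage beyond $k$, the series $(1-p)\sum_{n\le k}a_nz^n$ has norm $2$ and vanishes at $1$. So $\gamma\in\ell^1$ and $\gamma(1)=b_\infty$. Aperiodic positive recurrent renewal sequences $v$, $v'$ have bounded variation and positive limits. Thus (\ref{W}) includes the equivalence $a_nv_n=a_n'v_n'$ used in \cite{AK}, \cite{ALP}.}
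\end{remark}

\noindent
For $0<\alpha\le1$ we define a reference law $p^{(\alpha)}$ by
$$
1-p^{(\alpha)}(z)=(1-z)^\alpha\quad(\alpha<1),\qquad1-p^{(1)}(z)=(1-z)\sum_{n\ge0}\frac{z^n}{n+1},
$$
and write $R_\alpha$ for its renewal shift. Its tail $d_n^{(\alpha)}$ satisfies (\ref{R}), with constant $c_\alpha=1/\Gamma(1-\alpha)$ for $\alpha<1$ and $c_1=1$.

\begin{lemma}\label{tail}
If the tail of a law $p$ satisfies {\rm(\ref{R})}, then $(1-p)/(1-p^{(\alpha)})$ belongs to $\ell^1$ and takes the value $c/c_\alpha$ at $z=1$.
\end{lemma}
\proof
Recall that $1-p=(1-z)\sum d_nz^n$. Let first $\alpha=1$ and $D(z)=\sum z^n/(n+1)$. Then $\sum d_nz^n=cD+e$ with $e\in\ell^1$. The sequence $1/(n+1)$ is log-convex, so by Kaluza's theorem \cite{Ka} the series $1-1/D$ has non-negative coefficients. Their sum is $1$, since $D(1)=\infty$. The quotient is $c+e/D$, and the assertion follows.

\noindent
Let now $\alpha<1$ and $\lambda=c/c_\alpha$. For $u>0$ put
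$$
x(u)=\#\{n\ge0:d_n>u\},\qquad y(u)=\#\{n\ge0:\lambda d^{(\alpha)}_n>u\}.
$$
Then $1-p=\int_0^\infty(1-z^{x(u)})\,du$, and similarly for $\lambda(1-p^{(\alpha)})$. So
\begin{equation}\label{quant}
\frac{1-p(z)}{(1-z)^\alpha}=\lambda+\int_0^\infty\bigl(z^{y(u)}-z^{x(u)}\bigr)(1-z)^{-\alpha}\,du .
\end{equation}
The coefficients $w_n$ of $(1-z)^{-\alpha}$ decrease to zero. Hence the coefficients of the integrand sum to zero, and its norm is
$$
2\sum_{n<|x-y|}w_n=O(|x-y|^\alpha).
$$
Both $x(u)$ and $y(u)$ vanish for large $u$. As $u\to0$ both are $(c/u)^{1/\alpha}(1+O(u^\delta))$ for some $\delta>0$, so that $|x-y|^\alpha=O(u^{-1+\alpha\delta})$. The integral in (\ref{quant}) therefore converges in $\ell^1$.
\qed

\noindent
Propositions \ref{reg} and \ref{wiener}, with Lemma \ref{tail} applied to $q$, give the following.

\begin{corollary}\label{stable}
If a Gibbs tower $X$ satisfies {\rm(\ref{R})}, then $X\approx(c/c_\alpha)R_\alpha$.
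\end{corollary}

\section{Entropy and Markov models}\label{entropy}
To pass from $\approx$ to $\cong$ we need factors of small entropy over which the system is Bernoulli. They play the part which the weak Pinsker property plays in finite measure (see \cite{Au}). For a set $E$ of finite positive measure, let $e(E)$ be $m(E)$ times the entropy of the law of the return time in $X_E$.

\begin{lemma}\label{small}
Let $X$ be a Gibbs tower with $H(p)<\infty$. For a letter $b$, let $E_b=\{(\s,0):\s_0=b\}$ and let $Y_b$ be the factor generated by $E_b$. Then $X\to Y_b$ is Bernoulli, and $\inf_be(E_b)=0$.
\end{lemma}
\proof
Write $\rho(b)$ for the measure of $E_b$. Take as new letters the words $b\,b_1\dots b_k$ with $k\ge0$ and all $b_i\ne b$, and add up the heights along each word. The conditional probability of such a word, given the following ones, is the product of the values of $\psi$ along it. So Property 1 holds with the constant $C_0/(1-\theta)$, and Property 2 is clear. Thus $X$ is $\rho(b)$ times a Gibbs tower whose height factor corresponds to $Y_b$. The first assertion follows from Proposition \ref{reg}.

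\noindent
The mean length of a word is $\mu=1/\rho(b)$. Fix $L$. The return time to $E_b$ is determined by three data: the sum of the heights not exceeding $L$, the number of heights exceeding $L$, and the list of the latter. A non-negative integer variable of mean at most $s$ has entropy at most $1+\log(1+s)$. The list is estimated as in Proposition \ref{reg}. This gives
$$
e(E_b)\le\frac{2+2\log(1+L\mu)}{\mu}-\sum_{n>L}p_n\log p_n .
$$
The alphabet is infinite, so $\mu$ can be made arbitrarily large. Let $\mu\to\infty$ and then $L\to\infty$.
\qed

\begin{lemma}\label{join}
Let $E$, $E'$ be sets of finite positive measure in a system, and let $Z$ be the factor they generate. Then $h(Z)\le e(E)+e(E')$.
\end{lemma}
\proof
We may assume that the right side is finite. Let $D=E\cup E'$. The partition $\zeta$ of $D$ according to the return time to $D$ and to membership of $E$ and $E'$ generates $Z_D$. Fix $\delta>0$ and put $n_1=\lceil n(m(E)/m(D)+\delta)\rceil$. Define $n_2$ in the same way from $E'$.

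\noindent
By the ergodic theorem, with probability tending to one, the $\zeta$-name of length $n$ is determined by the first entrance times into $E$ and $E'$, the next $n_1$ return times to $E$, and the next $n_2$ return times to $E'$. The entrance times are bounded on a set of probability close to one.

\noindent
Let $\pi$ be the law of the return time $\varphi$ to $E$. The ergodic theorem, applied to $-\log\pi(\varphi)$, shows that with probability tending to one the list of $n_1$ return times has $\pi^{\otimes n_1}$-mass at least $\exp(-n_1(H(\pi)+\delta))$. There are at most $\exp(n_1(H(\pi)+\delta))$ such lists. The same holds for $E'$. So for large $n$ a set of probability at least $1/2$ is covered by
$$
\exp\Bigl(n\,\frac{e(E)+e(E')}{m(D)}+O(\delta)\,n\Bigr)
$$
names. Apply the Shannon--McMillan theorem to the finite coarsenings of $\zeta$, and let $\delta\to0$.
\qed

\begin{proposition}\label{cancel}
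Let $X$, $X'$ be Gibbs towers with $H(p),H(p')<\infty$. If $X\approx\lambda X'$ and $h(X)=\lambda h(X')$, then $X\cong\lambda X'$.
\end{proposition}
\proof
Identify $X\times B$ and $\lambda X'\times B$ with a single system $W$. By Lemma \ref{small} there are sets $E\subset X$ and $E'\subset\lambda X'$, generating factors $Y$ and $Y'$, such that $X\to Y$ and $\lambda X'\to Y'$ are Bernoulli and
$$
e(E)+e(E')<h(X).
$$
Let $Z$ be the factor of $W$ generated by $E$ and $E'$. By Lemma \ref{join}, $h(Z)<h(X)$. In particular $Y$, $Y'$ and $Z$ have finite entropy. The maps $W\to Y$ and $W\to Y'$ are Bernoulli, hence so are $Z\to Y$ and $Z\to Y'$.

\noindent
Let $\tilde Z$ be a Bernoulli extension of $Z$ with entropy $h(X)$. Then $\tilde Z$ and $X$ are Bernoulli extensions of $Y$ with the same entropy, so $\tilde Z\cong X$ by Lemma \ref{rel}. Arguing over $Y'$, we get $\tilde Z\cong\lambda X'$.
\qed

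\noindent
We can now state the two results which need no regularity of the tail.

\begin{theorem}\label{chains}
Let $X$, $X'$ be the Markov shifts of two irreducible, aperiodic, null recurrent chains. Let $p$, $p'$ be the laws of the return times to reference states of mass one, and assume $H(p),H(p')<\infty$. If {\rm(\ref{W})} holds and $h(X)=\gamma(1)h(X')$, then $X\cong\gamma(1)X'$.
\end{theorem}
\proof
The height factors are $R_p$ and $R_{p'}$. By Propositions \ref{reg} and \ref{wiener}, $X\approx R_p\approx\gamma(1)R_{p'}\approx\gamma(1)X'$. Apply Proposition \ref{cancel}.
\qed

\noindent
For Markov shifts $H(p)\le h(X)$, so the assumption on $H(p)$ is automatic in finite entropy.

\begin{theorem}\label{markov}
Every Gibbs tower with $H(p)<\infty$ is isomorphic to a Markov shift.
\end{theorem}
\proof
By Proposition \ref{reg}, $X\approx\beta R_q$ with $H(q)<\infty$. By Lemma \ref{small}, $\beta R_q$ is a Bernoulli extension of a factor $Y_b$ generated by a set with $e(E_b)<h(X)$. The return times to a letter in an independent sequence are independent. So $Y_b$ is a multiple of a renewal shift, of entropy $e(E_b)$. Attaching marks, we obtain a Markov shift $X'\approx Y_b\approx X$ with $h(X')=h(X)$. Apply Proposition \ref{cancel}.
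\qed

\section{The classification}\label{class}
That $\alpha$ and $c$ are invariants follows from Aaronson's theory of the asymptotic type \cite{Aa1}. We give a short proof by logarithmic averages, in the manner of Chung and Erd\H os \cite{CE}, because the same lemma is needed in the next section.

\noindent
For a renewal process of law $p$ started at $0$, let $N_n$ be the number of renewals in $[0,n]$, and let $U_n=\E N_n=a_0+\dots+a_n$. Define $N_n'$ and $U_n'$ in the same way from $p'$.

\begin{lemma}\label{log}
Suppose that $U_n'/U_n\to L\in[0,\infty)$. Then
$$
\frac1{\log U_b}\sum_{n<b}N_n'\Bigl(\frac1{U_n}-\frac1{U_{n+1}}\Bigr)\longrightarrow L\quad\hbox{in probability as }b\to\infty .
$$
If moreover $\lambda R_p$ and $\lambda'R_{p'}$ are factors of one system, then $L=\lambda'/\lambda$.
\end{lemma}
\proof
Call the sum $S$. Its mean is $\sum_{n<b}(U_n'/U_n)\,a_{n+1}/U_{n+1}=(L+o(1))\log U_b$. Also, $S$ is the sum over the renewal epochs $k$ of the non-increasing weights $w_k=(1/U_k-1/U_b)^+$. Use $w_{k+l}\le1/U_k$ for $l\le k$, and $w_{k+l}\le w_l$ for $l>k$. This gives
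$$
\E S^2\le2\sum_{k,l\ge0}a_k'a_l'\,w_kw_{k+l}\le2\sup_k\frac{U_k'}{U_k}\;\E S+(\E S)^2 .
$$
The variance is $O(\log U_b)$, and the first assertion follows.

\noindent
In a common extension let $E$, $E'$ be the preimages of the two bases, of measures $\lambda$, $\lambda'$. Composing one factor map with a power of $T$, we may assume that $m(E\cap E')>0$. The first assertion holds on $E\cap E'$ for $N'$, with limit $L$, and for $N$, with limit $1$. By Hopf's ratio ergodic theorem $N_n'/N_n\to\lambda'/\lambda$ almost everywhere. Hence $L=\lambda'/\lambda$.
\qed

\begin{theorem}\label{main}
Let $X$ and $X'$ be Gibbs towers satisfying {\rm(\ref{R})}, with constants $(\alpha,c)$, $(\alpha',c')$ and entropies $h,h'\in(0,\infty]$.
\begin{enumerate}
\item $X\cong\lambda X'$ for some $\lambda>0$ if and only if $\alpha=\alpha'$ and $h/c=h'/c'$.
\item $\lambda X'$ is a factor of $X$ for some $\lambda>0$ if and only if $\alpha=\alpha'$ and $h'/c'\le h/c$.
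\end{enumerate}
In both cases $\lambda=c/c'$. Every pair $(\alpha,h/c)\in(0,1]\times(0,\infty]$ occurs.
\end{theorem}
\proof
Suppose that $\alpha=\alpha'$ and let $\lambda=c/c'$. By Corollary \ref{stable}, $X\approx\lambda X'$. If $h=\lambda h'$, Proposition \ref{cancel} gives $X\cong\lambda X'$. If $h>\lambda h'$, attach marks to $X'$ to obtain a Gibbs tower $X''$ of entropy $h/\lambda$. Then $X\cong\lambda X''$, which has $\lambda X'$ as a factor.

\noindent
Conversely, let $\lambda X'$ be a factor of $X$. By Corollary \ref{stable}, both $(c/c_\alpha)R_\alpha$ and $(\lambda c'/c_{\alpha'})R_{\alpha'}$ are factors of $X\times B$. By Karamata's theorem, the sequence $U_n$ of $R_\alpha$ is asymptotic to $n^\alpha/\Gamma(1+\alpha)$ if $\alpha<1$, and to $n/\log n$ if $\alpha=1$. If $\alpha\ne\alpha'$, Lemma \ref{log} would apply with $L=0$ to the two shifts in a suitable order, which is impossible. So $\alpha=\alpha'$, and the lemma with $L=1$ gives $c=\lambda c'$. Finally $\lambda h'\le h$, with equality for an isomorphism.

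\noindent
The renewal shift with $d_n=\min(1,c\,n^{-\alpha})$ has entropy $O(\log c)$ as $c\to\infty$. So $h/c$ takes arbitrarily small values, and all larger ones are reached by attaching marks.
\qed

\noindent
In Example 2 the letters are the heights. Then $h\le H(p)=h(R_p)$, with equality only if the letters are independent. The relation between a system and its Markov approximation is therefore the following.

\begin{corollary}
Let $X$ be the natural extension of one of the systems of {\rm\cite{Is}}, satisfying {\rm(\ref{R})}. Then $X\times B\cong R_p\times B$, and $X$ is a factor of $R_p$. The two are isomorphic if and only if the times between visits to the state $1$ are independent.
\end{corollary}

\section{The role of the error term}\label{error}
One might expect Theorem \ref{main} to hold whenever $d_n\sim c\,n^{-\alpha}$. The obstruction is that ergodic averages, although they can converge arbitrarily slowly, cannot oscillate too often. We use the variational ergodic theorem \cite{Bo}, \cite{JKRW} in the following form.
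\begin{itemize}
\item {\sl Let $M_kf$ be the ergodic averages of a bounded function in a probability preserving system. Then almost everywhere the supremum of $\sum_i|M_{k_{i+1}}f-M_{k_i}f|^3$ over all increasing sequences $(k_i)$ is finite.}
\end{itemize}

\begin{theorem}\label{counter}
For every $0<\alpha\le1$ there are two aperiodic Markov shifts $X$, $X'$ with the same finite entropy and with $d_n\sim d_n'\sim c_\alpha n^{-\alpha}$, such that for no $\lambda>0$ are $X$ and $\lambda X'$ factors of one system.
\end{theorem}
\proof
Let $p=p^{(\alpha)}$, with tail $d_n$. It is enough to find an aperiodic $p'$ with $d_n'\sim d_n$ such that $R_p$ and $\lambda R_{p'}$ never have a common extension. The two entropies are then finite, and can be made equal by attaching marks.

\noindent
Put $L_0=1$ and $L_i=1+(-1)^i/\log(i+2)$ for $i\ge1$. Let $b_0=1$, $d_0'=1$ and $d_1'=d_1$, so that $p_1'>0$. Suppose that $d_n'$ has been defined for $n\le b_{i-1}$. Continue it provisionally by
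$$
d_n'=\min\bigl(d'_{b_{i-1}},\ d_n/L_i\bigr),\qquad n>b_{i-1}.
$$
For the provisional law, Karamata's theorem gives $U_n'/U_n\to L_i$. Consider
$$
S_i'=\frac1{\log U_{b_i}}\sum_{b_{i-1}\le n<b_i}N_n'\Bigl(\frac1{U_n}-\frac1{U_{n+1}}\Bigr),
$$
and let $S_i$ be the same expression with $N_n$ in place of $N_n'$. By Lemma \ref{log} we can choose $b_i>b_{i-1}$ so large that $d'_{b_i}=d_{b_i}/L_i$ and
\begin{equation}\label{bc}
\Prob(|S_i'-L_i|>2^{-i})\le2^{-i},\qquad\Prob(|S_i-1|>2^{-i})\le2^{-i}.
\end{equation}
Keep the provisional values for $n\le b_i$, and proceed to the next step. The law of $S_i'$ depends only on these values, so (\ref{bc}) holds for the final law $p'$. For $b_{i-1}<n\le b_i$ the ratio $d_n/d_n'$ lies between $L_{i-1}$ and $L_i$. Hence $d_n'\sim d_n$.

\noindent
Suppose that there is a common extension. Take $E$, $E'$ with $m(E\cap E')>0$ as in Lemma \ref{log}, and put $\vartheta_n=N_n'/N_n$ on $E\cap E'$. By (\ref{bc}) and the Borel--Cantelli lemma, $S_i'/S_i=L_i+O(2^{-i})$ almost everywhere on this set. The quotient $S_i'/S_i$ is a weighted mean of $\vartheta_n$ over $b_{i-1}\le n<b_i$. So we can choose $n_i$ in that range with $\vartheta_{n_i}\ge S_i'/S_i$ for even $i$, and $\vartheta_{n_i}\le S_i'/S_i$ for odd $i$. Then
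$$
\sum_i|\vartheta_{n_{i+1}}-\vartheta_{n_i}|^3=\infty .
$$
On the other hand $\vartheta_n=M_k1_{E'}/M_k1_E$, where the averages refer to the first return map to $E\cup E'$, and $k$ is the number of visits to that set in $[0,n]$. On $E$ the denominators are positive and have a positive limit. By the variational ergodic theorem the last sum is finite almost everywhere, a contradiction.
\qed

\begin{remark}{\rm
We do not know whether condition (\ref{W}) is necessary for $R_p\approx\lambda R_{p'}$. If it is, Theorem \ref{chains} classifies all aperiodic null recurrent Markov shifts of finite entropy.}
\end{remark}

\section{Appendix: interval maps with indifferent fixed points}
Let $F:[0,1]\to[0,1]$ satisfy the following assumptions.
\begin{enumerate}
\item For some $0<x_1<1$, the branches of $F$ on $I_0=[0,x_1]$ and $I_1=[x_1,1]$ extend to $C^2$ diffeomorphisms onto $[0,1]$.
\item $F(0)=0$, $DF(0)=1$, and $|DF|>1$ at all other points of $I_0$ and $I_1$.
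\item $F(x)=x+r\,x^{1+s}+O(x^{1+s+t})$ as $x\to0$, where $r,t>0$ and $s\ge1$.
\end{enumerate}
Let $x_0=1$ and let $x_{n+1}$ be the preimage of $x_n$ in $I_0$. The first passage time $\tau(x)=1+\min\{n\ge0:F^nx\in I_1\}$ equals $n$ on $J_n=(x_n,x_{n-1})$. The map $G=F^\tau$ is uniformly expanding and sends each $J_n$ onto $(0,1)$.

\noindent
The intervals $F^kJ_n=J_{n-k}$, $0\le k<n$, are disjoint, so $G$ has uniformly bounded distortion. Consequently, for $x,y\in J_n$, one has $|F^kx-F^ky|\le C|J_{n-k}|\,|Gx-Gy|$. Summing over $k$ gives
$$
\Bigl|\log\frac{DG(x)}{DG(y)}\Bigr|\le C\,|Gx-Gy| .
$$
As is well known, $G$ then has an ergodic invariant probability $\rho$ with a positive Lipschitz density $f$. Furthermore $F$ has an infinite, absolutely continuous invariant measure $\mu$, and $F$ carries the restriction of $\mu$ to $I_1$ onto $\rho$ (see \cite{Th1}, \cite{Is}).

\noindent
Code the points by the sequence $(\tau(G^ix))_{i\ge0}$. Property 1 holds with $\psi=f/(|DG|\cdot f\circ G)$. Inducing on $I_1$ identifies the natural extension of $(F,\mu)$ with the corresponding Gibbs tower. By assumption 3,
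$$
x_{n+1}^{-s}-x_n^{-s}=rs+O\bigl(x_{n+1}^{\min(s,t)}\bigr),
$$
and so $x_n=(rsn)^{-1/s}(1+O(n^{-\epsilon}))$ for some $\epsilon>0$. Since $d_n=\int_0^{x_n}f\,dx$, condition (\ref{R}) holds with $\alpha=1/s$ and $c=f(0)(rs)^{-1/s}$. By Rokhlin's formula for the entropy, the ratio $h/c$ is
$$
\kappa(F)=\frac{(rs)^{1/s}}{f(0)}\int_0^1\log|DG|\;f\,dx .
$$
Theorem \ref{main} now takes the following form.

\begin{theorem}
Let $F$ and $\tilde F$ satisfy assumptions 1--3, with exponents $s$ and $\tilde s$. Their natural extensions are isomorphic, up to a rescaling of the measure, if and only if $s=\tilde s$ and $\kappa(F)=\kappa(\tilde F)$. Up to a rescaling, the natural extension of $\tilde F$ is a factor of that of $F$ if and only if $s=\tilde s$ and $\kappa(\tilde F)\le\kappa(F)$.
\end{theorem}

\begin{remark}{\rm
The Farey map violates assumption 2 at $x=1$, but its map $G$ is the Gauss map, which satisfies Property 1. Here $d_n=\log_2(1+1/(n+1))$ and $h=\pi^2/(6\log2)$. Its natural extension is therefore the unique system in Theorem \ref{main}, up to isomorphism and rescaling, with $\alpha=1$ and $h/c=\pi^2/6$.}
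\end{remark}

\end{document}
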